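\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\twosum}[2]{\sum_{\substack{#1\\#2}}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{Fractional Moments of $\zeta'(\rho)$ Without the Riemann Hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The discrete moments
\[J_k(T):=\sum_{0<\gamma\le T}|\zeta'(\rho)|^{2k},\]
in which $\rho=\beta+i\gamma$ runs over the non-trivial zeros of
$\zeta(s)$, were conjectured by Gonek \cite{G2} and Hejhal \cite{Hej}
to satisfy
\begin{equation}\label{GH}
J_k(T)\asymp_k T(\log T)^{(k+1)^2}.
\end{equation}
For positive $k$ this is now known on the Riemann Hypothesis. Gonek
\cite{G1} treated the case $k=1$ and Ng \cite{Ng} the case $k=2$. The
general upper bound is due to Kirila \cite{Kir}. The lower bound comes
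from work of Milinovich and Ng \cite{MN}, Gao \cite{Gao}, and Benli,
Elma and Ng \cite{BEN}.

One would like to dispense with the hypothesis. For the integral of
$|\zeta(\tfrac12+it)|^{2k}$ this has been done when $0\le k\le 2$, by
Heap, Radziwi\l\l\ and Soundararajan \cite{HRS} and Heap and
Soundararajan \cite{HS}. By contrast (\ref{GH}) seems not to have been
proved unconditionally for any positive $k$. The unconditional
estimates of Garaev \cite{Gar}, and of Laurin\v{c}ikas and Steuding
\cite{LS}, concern only the zeros on the critical line. The remaining
zeros cause a real difficulty, since the functional equation gives
\begin{equation}\label{fe}
|\zeta'(\rho)|\asymp\gamma^{1/2-\beta}|\zeta'(\rho^*)|,
\qquad\rho^*:=1-\overline{\rho}.
\end{equation}
Thus a sparse set of zeros to the left of the line might dominate
$J_k(T)$. We shall show that this does not happen when $k<2/3$. All
our results are unconditional.

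\begin{theorem}\label{T1}
Let $0<k<2/3$. Then for all large $T$ we have
\[J_k(T)\asymp_k T(\log T)^{(k+1)^2}.\]
\end{theorem}
\begin{theorem}\label{T2}
Let $0<k\le 2$ and $0\le A<4/3$. Then for $T\ge 2$ we have
\[\twosum{0<\gamma\le T}{\beta\ge 1/2}T^{A(\beta-1/2)}|\zeta'(\rho)|^{2k}
\ll_{k,A}T(\log T)^{(k+1)^2}.\]
\end{theorem}
For example the case $k=1/2$ of Theorem \ref{T1} reads
\[\sum_{0<\gamma\le T}|\zeta'(\rho)|\asymp T(\log T)^{9/4}.\]
Theorem \ref{T2} shows that Ng's bound $O(T\log^9T)$ for the fourth
moment needs no hypothesis if one sums over the zeros with
$\beta\ge\tfrac12$.

The same estimates apply to the joint moments considered by Hughes
\cite{Hu}. Curran and Heycock \cite{CH} proved the lower bound in the
next theorem, and the upper bound when $h\le k$. We supply the upper
bound in the remaining range.
\begin{theorem}\label{T3}
Let $0<k\le 2$ and $0\le h<k+\tfrac12$. Then for all large $T$ we have
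\[\int_T^{2T}|\zeta(\tfrac12+it)|^{2k-2h}|\zeta'(\tfrac12+it)|^{2h}dt
\asymp_{k,h}T(\log T)^{k^2+2h}.\]
\end{theorem}

Theorem \ref{T2} may be compared with the density estimate
\[N(\sigma,T)\ll T^{1-A(\sigma-1/2)}\log T,\]
which was proved by Selberg \cite{Sel} for $A=1/4$ and by Jutila
\cite{Jut} for $A<1$, and was announced by Conrey \cite{Con} for
$A<8/7$. We cannot simply quote such a result. The moments come from a
thin set of ordinates at which a partial Euler product is large, and
we need the density estimate relative to that set, with no loss of
logarithms. We therefore carry out the zero detection of Ingham
\cite{Ing} with a weight, which is built by the method of Harper
\cite{Har}, Radziwi\l\l\ and Soundararajan \cite{RS}, and \cite{HRS}.

The constant $4/3$ is the rate at which Ingham's exponent
$3(1-\sigma)/(2-\sigma)$ decreases at $\sigma=\tfrac12$. It accounts
for the range in Theorem \ref{T1}, and we have not been able to prove
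the upper bound in (\ref{GH}) for any $k\ge 2/3$.

\section{Weighted Mean-Value Integrals}

We suppose that $T$ is large and put $L=\log T$. We fix a number
$\ep\in(0,\tfrac1{10}]$ and an integer $R\ge 2$, whose values will be
chosen after (\ref{eta}). Implied constants, and the constants denoted
by $C$, may depend on $\ep$ and $R$, and on the fixed exponents and
smooth functions which occur. For a smooth function $\psi$ of compact
support we define the rapidly decreasing function $\widehat\psi$ by
\[\psi(x)=\int_{-\infty}^{\infty}\widehat\psi(v)e^{-ivx}dv.\]

Let $f$ be the random completely multiplicative function whose values
$f(p)$ are independent and uniformly distributed on the unit circle.
Given a Dirichlet polynomial $P(s)=\sum b_nn^{-s}$ we write
$P[f]=\sum b_nf(n)n^{-1/2}$. If $P$ has length at most $T$ then the
usual mean-value theorem states that
\begin{equation}\label{mvt}
\int_T^{3T}|P(\tfrac12+it)|^2dt\ll T\,\E|P[f]|^2.
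\end{equation}
By a \emph{smoothed polynomial of type} $r\in\R$ we shall mean a sum
\[D(s)=\sum_{n}a(n)\psi\left(\frac{\log n}{L}\right)n^{-s},\]
with $\psi$ fixed, smooth and of compact support, in which either
$a(n)=\mu^2(n)r^{\omega(n)}$, or else $r=1$ and $a(n)=1$ for all $n$.
We associate to $a(n)$ the product
\[Z(w):=\prod_{p\le T}Z_p(w),\qquad
Z_p(w):=\sum_{j\ge 0}a(p^j)f(p)^jp^{-j(1/2+w)}.\]

We first require an analogue of (\ref{mvt}) with a factor $|\zeta|^4$.
Here we take $a(n)=1$. Suppose that $P$ has length at most
$T^{\vartheta}$, with $b_n\ll_{\delta}n^{\delta}$ for every
$\delta>0$. Let $\Psi\ge 0$ be smooth and supported in $[1,2]$, and
let $z_1,\ldots,z_4\ll L^{-1}$. Bettin, Bui, Li and Radziwi\l\l\
\cite[Theorem 1.1]{BBLR} show that
\[I(\mathbf{z}):=\int_{-\infty}^{\infty}
\prod_{j=1}^2\zeta(\tfrac12+z_j+it)\prod_{j=3}^4\zeta(\tfrac12+z_j-it)
\,|P(\tfrac12+it)|^2\Psi(t/T)dt\]
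is a sum of six main terms, with an error
$O(T^{1/2+2\vartheta+\delta}+T^{3/4+\vartheta+\delta})$. Each main
term has the shape
\[\Delta(\mathbf{w})\int_{0}^{\infty}(t/2\pi)^{z}\Psi(t/T)dt.\]
Here $z\ll L^{-1}$, the numbers $w_1,\ldots,w_4$ are
$\pm z_1,\ldots,\pm z_4$ in some order, and $\Delta(\mathbf{w})$ is
the meromorphic continuation of the diagonal sum
\[\sum_{mn_1n_2=m'n_3n_4}\frac{b_m\overline{b_{m'}}}{\sqrt{mm'}}
\prod_{j=1}^4n_j^{-1/2-w_j}.\]
No prime $p>T$ divides $mm'$. If we separate these primes, and write
$\zeta_T(s)=\zeta(s)\prod_{p\le T}(1-p^{-s})$, we therefore obtain
\[\Delta(\mathbf{w})=
\E\left(|P[f]|^2Z(w_1)Z(w_2)\overline{Z(\overline{w_3})Z(\overline{w_4})}\right)
\frac{\prod_{i=1}^2\prod_{j=3}^4\zeta_T(1+w_i+w_j)}
{\zeta_T(2+w_1+w_2+w_3+w_4)}.\]

By the maximum modulus principle $I(\mathbf{0})$ is at most the
maximum of $|I(\mathbf{z})|$ over the circles $|z_j|=j/L$. On these
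circles $|w_i+w_j|\asymp L^{-1}$ for $i\ne j$, so that the last
fraction is $O(1)$ by Mertens' theorem. We apply H\"older's inequality
to the expectation, and cover $[T/2,4T]$ using boundedly many weights
$\Psi(t/T')$ with $T'\asymp T$. This gives us our first lemma.

\begin{lemma}\label{fourth}
If $P$ has length at most $T^{1/10}$, and $b_n\ll_\delta n^\delta$ for
every $\delta>0$, then
\[\int_{T/2}^{4T}|\zeta(\tfrac12+it)|^4|P(\tfrac12+it)|^2dt\ll
T^{9/10}+T\max_{|w|\le 4/L}\E\left(|Z(w)|^4|P[f]|^2\right).\]
\end{lemma}

It will be convenient to replace $\zeta(s)$ by a long Dirichlet
polynomial. We fix a smooth function $\phi$ of compact support which
is non-increasing on $[0,\infty)$, equal to 1 on $[0,\tfrac12]$, and
zero on $[1,\infty)$. We then set
\[Q(s):=\sum_n\phi\left(\frac{\log n}{4L}\right)n^{-s}
=\frac{-1}{2\pi i}\int_{(2)}\zeta(s+w)
\left\{\int_{1/2}^1\phi'(x)T^{4xw}dx\right\}\frac{dw}{w}.\]
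The inner integral is $O((1+|w|)^{-50}\max(T^{2\Re w},T^{4\Re w}))$.
On moving the line of integration to $\Re w=-20$ we find that the new
integral and the residue at $w=1-s$ are both negligible, whence
\begin{equation}\label{Q}
Q(s)=\zeta(s)+O(T^{-10})\qquad(0\le\Re s\le 2,\;\;T/2\le\Im s\le 4T).
\end{equation}

We next construct the weight. Let $j_0$ be the least integer with
$(4R+1)2^{-j_0}\le\ep$. For $j\ge j_0$ we put
\[I_j:=\left(T^{4^{-j-1}},T^{4^{-j}}\right],\qquad
B_j(s):=\sum_{p\in I_j}p^{-s}.\]
Then $\sum_{p\in I_j}p^{-1}\ll 1$, and $B_j$ vanishes identically once
$4^j>2L$. For each $t$ let $\nu(t)$ be the least integer $\nu\ge j_0$
such that $|B_j(\tfrac12+it)|\le 2^j$ for every $j>\nu$. Our weight is
\[W(t):=\exp\Big\{\sum_{j>\nu(t)}\Re B_j(\tfrac12+it)\Big\}.\]
We note that $\nu(t)\ll\log L$ and $\log W(t)\ll\sqrt{L}$, so that
\begin{equation}\label{Wsize}
T^{-1}\le W(t)\le T.
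\end{equation}

The powers of $W$ can be majorized by short Dirichlet polynomials.
Write $e_m(z)=\sum_{i\le m}z^i/i!$, and observe that
\begin{equation}\label{taylor}
|e_m(z)-e^z|\le e^{-m}\sum_{i>m}\frac{(e|z|)^i}{i!}\le e^{3|z|-m}.
\end{equation}
Let $m_j=(4R+1)2^j$. For a real number $\xi$ with $|\xi|\le R$ we
define
\[P_{\nu}(s):=\left(2^{-\nu}B_\nu(s)\right)^{2^\nu}
\prod_{j>\nu}e_{m_j}(\xi B_j(s)),\]
the first factor being omitted when $\nu=j_0$. The length of $P_\nu$
is at most $T^{\ep}$, by our choice of $j_0$. Its coefficients are
bounded by the multiplicative function with value $R^i/i!$ at $p^i$,
and so are $O_\delta(n^\delta)$.

Suppose that $\nu(t)=\nu$ and $s=\tfrac12+it$. Then the first factor
of $P_\nu(s)$, if present, has modulus at least 1. By (\ref{taylor})
the factor indexed by $j$ has modulus at least
$(1-e^{-2^j})|\exp(\xi B_j(s))|$. Hence
\begin{equation}\label{maj}
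W(t)^{2\xi}\ll|P_\nu(\tfrac12+it)|^2\qquad(\nu(t)=\nu).
\end{equation}

We claim that if $Z$ is of type $r$, and $q\ge 0$ is a fixed integer,
then
\begin{equation}\label{model}
\E\left(|Z(w)|^{2q}|P_\nu[f]|^2\right)\ll
2^{-\nu}(2+|w|L)^CL^{(\xi+qr)^2},
\end{equation}
uniformly in $\nu$ and for $\Re w\ll L^{-1}$. To prove this we start
from the formula
\begin{equation}\label{local}
\E\left|\exp(zf(p)p^{-1/2})Z_p(w)^q\right|^2
=1+\frac{|z+qrp^{-w}|^2}{p}+O(p^{-2}),
\end{equation}
which holds for $p\le T$ and bounded $z$, by Parseval's identity. Put
$G_j=\prod_{p\in I_j}|Z_p(w)|^{2q}$. Since
$e^{\lambda|y|}\le\sum_{u^4=1}|e^{\lambda uy}|^2$ for $\lambda\ge 0$,
it follows from (\ref{local}) that
\begin{equation}\label{expm}
\E\left(e^{\lambda|B_j[f]|}G_j\right)\ll_\lambda 1
\end{equation}
uniformly in $j$.

By independence the expectation in (\ref{model}) is a product of
contributions from the separate ranges of primes. For $j>\nu$ we see
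from (\ref{taylor}) that
\[|e_{m_j}(\xi B_j[f])|^2\le|\exp(\xi B_j[f])|^2+3e^{6R|B_j[f]|-m_j}.\]
Thus (\ref{local}) and (\ref{expm}) show that $I_j$ contributes at most
\[\left(1+O(e^{-m_j})\right)\exp\Big\{\sum_{p\in I_j}
\Big(\frac{|\xi+qrp^{-w}|^2}{p}+\frac{C}{p^2}\Big)\Big\}.\]
Now $|\xi+qrp^{-w}|^2=(\xi+qr)^2+O(\min(1,|w|\log p))$, and
\begin{equation}\label{mert}
\sum_{p\le x}\frac{\min(1,|w|\log p)}{p}\ll\log(2+|w|\log x)
\qquad(x\ge 2).
\end{equation}
The product over $j>\nu$ is therefore $O((2+|w|L)^CL^{(\xi+qr)^2})$.
For the range $I_\nu$ we use the inequality
$(y/K)^{2K}\le e^{6y-4K}$, valid for $y\ge 0$, with $K=2^\nu$. By
(\ref{expm}) this range contributes $O(\exp(-2^{\nu+2}))$, and the
same bound holds when $\nu=j_0$, since $j_0$ is fixed. Lastly the
primes in $(T^{4^{-\nu}},T]$ contribute $O(e^{C\nu})$, by
(\ref{local}). This establishes (\ref{model}).

We now fix a real number $\kappa$ with $|\kappa|+2\le R$, and for
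$u\ge 1$ we introduce the norms
\[\|F\|_u:=\left\{\frac{1}{TL^{\kappa^2}}
\int_T^{3T}|F(t)|^uW(t)^{2\kappa}dt\right\}^{1/u}.\]

\begin{lemma}\label{norms}
We have $\|1\|_1\ll 1$, and for all real $v$ we have
\[\left\|Q(\tfrac12+it+iv/L)W(t)^{-1}\right\|_4\ll(2+|v|)^C.\]
Let $D$ be a smoothed polynomial of type $r$ and length at most
$T^{(1-\ep)/q}$, where $q$ is a positive integer with
$|\kappa|+q|r|\le R$. Then
\[\left\|D(\tfrac12+it+iv/L)W(t)^{-r}\right\|_{2q}\ll(2+|v|)^C.\]
\end{lemma}

We begin with the last assertion. We split $[T,3T]$ according to the
value of $\nu(t)$ and use (\ref{maj}) with $\xi=\kappa-qr$. If
$D_v(s)=D(s+iv/L)$ then $D_v^qP_\nu$ has length at most $T$. Hence
(\ref{mvt}) bounds the $2q$-th power of the norm by a constant times
\[L^{-\kappa^2}\sum_\nu\E\left(|D_v[f]|^{2q}|P_\nu[f]|^2\right).\]
However
\[D_v[f]=\int_{-\infty}^{\infty}\widehat\psi(u)Z(i(u+v)/L)du.\]
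The required bound then follows from H\"older's inequality,
(\ref{model}) and the rapid decay of $\widehat\psi$. The same argument
with $q=0$ proves the first assertion.

The second assertion is trivial for $|v|>T/2$, in view of
(\ref{Wsize}). For $|v|\le T/2$ we may replace $Q$ by $\zeta$, using
(\ref{Q}) and (\ref{Wsize}). We then employ (\ref{maj}) with
$\xi=\kappa-2$, and apply Lemma \ref{fourth} to $P_\nu(s-iv/L)$. Since
$f(n)n^{iv/L}$ has the same distribution as $f(n)$, the expectation
which arises is $\E(|Z(w+iv/L)|^4|P_\nu[f]|^2)$, to which
(\ref{model}) applies. The terms $T^{9/10}$ total $O(T^{9/10}\log L)$,
and this completes the proof of Lemma \ref{norms}.

\section{Sums Over Zeros}

Our next task is to control values off the critical line by averages
on it. We shall use Lemma \ref{norms} for only finitely many
polynomials, and we fix an integer $C_0$ which is at least $C+2$ for
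each of the resulting constants $C$. For a Dirichlet polynomial $F$ we
set
\[F^\sharp(t):=\int_{-\infty}^{\infty}|F(\tfrac12+it+iv/L)|
\frac{dv}{(1+|v|)^{2C_0}}.\]

Suppose that the coefficients of $F$ are supported on
$T^y\le n\le T^{y'}$, with $y$ and $y'$ fixed. Choose a smooth
function $\psi$ which equals 1 on $[y,y']$ and is supported in
$[y-\ep/2,y'+\ep/2]$, and put $\psi_z(u)=\psi(u)e^{-zu}$. Then
\[F(\tfrac12+it+z/L)=\int_{-\infty}^{\infty}\widehat{\psi_z}(v)
F(\tfrac12+it+iv/L)dv.\]
If $x=\Re z$, repeated integration by parts yields
\[\widehat{\psi_z}(v)\ll\left(\frac{1+|z|}{1+|v|}\right)^{2C_0}
(e^{-yx}+e^{-y'x})e^{\ep|x|/2}.\]
We have therefore proved the following.

\begin{lemma}\label{shift}
If $F$ is supported on $T^y\le n\le T^{y'}$, then for $x=\Re z$ and
$|\Im z|\le 8$ we have
\[F(\tfrac12+it+z/L)\ll(e^{-yx}+e^{-y'x})e^{\ep|x|}F^\sharp(t).\]
\end{lemma}

We will not need to count the zeros in small discs, because a cluster
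of zeros forces the derivative to be small. Indeed let $F$ be regular,
and not identically zero, for $|z|\le 8$, with $|F(z)|\le G$ there.
Let $z_1,\ldots,z_n$ be its zeros in $|z|\le 2$. The maximum modulus
principle, applied to $F(z)/\prod(z-z_i)$, shows that
\begin{equation}\label{small}
|F(z)|\le(5/6)^nG\qquad(|z|\le 3).
\end{equation}
Hence $|F'(z_i)|\le(5/6)^nG$ by Cauchy's inequality. Since
$n(5/6)^{nb}$ is bounded for each $b>0$, we reach the next lemma.

\begin{lemma}\label{cluster}
With $F$ and $G$ as above we have $\sum_{i\le n}|F'(z_i)|^b\ll_bG^b$
for any $b>0$.
\end{lemma}

For the sake of the lower bound in Theorem \ref{T1} we shall include
two short polynomials in our main estimate. Given $k>0$ and $\theta>0$
we put $N=T^\theta$ and
\[x(n):=\mu^2(n)(k-1)^{\omega(n)}\phi\left(\frac{\log n}{\log N}\right),
\qquad
y(n):=\mu^2(n)k^{\omega(n)}\phi\left(\frac{2\log n}{\log N}\right).\]
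Then $X(s):=\sum x(n)n^{-s}$ and $Y(s):=\sum y(n)n^{-s}$ are smoothed
polynomials of types $k-1$ and $k$. We write
\[\Xi(\rho):=(|X(\rho)|+|X(\rho^*)|)(|Y(\rho)|+|Y(\rho^*)|).\]

\begin{lemma}\label{main}
Let $0\le A<4/3$, $0<b\le 4$ and $c\ge 0$, with $c=0$ if $b=4$. Put
$2\kappa=b+c(2k-1)$. If $\theta$ is fixed and sufficiently small in
terms of $A,b$ and $c$, then
\[\Sigma:=\twosum{T<\gamma\le 2T}{\beta\ge 1/2}
T^{A(\beta-1/2)}|\zeta'(\rho)|^b\,\Xi(\rho)^c\ll TL^{1+b+\kappa^2}.\]
\end{lemma}

For the proof we take integers $J\ge 3$ and $q\ge 1$, and suppose that
$\theta\le\min(\ep,(2q)^{-1})$. We choose a smooth function $\psi$ of
compact support, equal to 1 on $[0,1-2\ep]$ and zero on
$[1-\ep,\infty)$, and define
\[M(s):=\sum_n\mu(n)\psi\left(\frac{\log n}{L}\right)n^{-s},\qquad
S_j(s):=\sum_n\psi\left(\frac{j\log n}{L}\right)n^{-s}.\]
We decompose $Q$ as $D_2+\ldots+D_J$, where
\[D_2=Q-S_3,\qquad D_j=S_j-S_{j+1}\;\;(3\le j<J),\qquad D_J=S_J.\]
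Then $D_j$ is supported on $T^{y_j}\le n\le T^4$, with
\[y_j=\frac{1-2\ep}{j+1}\;\;(2\le j<J),\qquad y_J=0.\]
The longer pieces decay quickly to the right of the critical line,
while for the shorter pieces we have higher moments. We now put
\[V_j:=1+\frac{D_j^\sharp}{W},\qquad U:=(QM-1)^\sharp,\qquad
H:=\frac{X^\sharp Y^\sharp}{W^{2k-1}}.\]
Provided that $R$ is large enough, Lemma \ref{norms} and the
inequalities of Minkowski and H\"older give
\begin{equation}\label{three}
\|V_j\|_{2j}\ll 1,\qquad\|U\|_{4/3}\ll 1,\qquad\|H\|_q\ll 1.
\end{equation}
For the second of these we write $QM=(QW^{-1})(MW)$, and use the norms
$\|\cdot\|_4$ and $\|\cdot\|_2$ for the two factors.

For $t\in[T,3T]$ and an integer $a$ with $0\le a\le L/2$, let
$\mathcal{Z}(t,a)$ be the set of zeros for which
\[|\gamma-t|\le L^{-1},\qquad a\le(\beta-\tfrac12)L<a+1.\]
Then
\begin{equation}\label{toint}
\Sigma\ll L\sum_ae^{Aa}\int_T^{3T}\sum_{\rho\in\mathcal{Z}(t,a)}
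|\zeta'(\rho)|^b\,\Xi(\rho)^cdt.
\end{equation}
According to (\ref{Q}), (\ref{Wsize}) and Lemma \ref{shift} we have
\begin{equation}\label{sup}
\max_{|z|\le 8}\left|\zeta\left(\tfrac12+it+\frac{a+z}{L}\right)\right|
\ll W(t)\sum_{j=2}^Je^{-(y_j-\ep)a}V_j(t),
\end{equation}
the error in (\ref{Q}) being absorbed by the term $j=J$. Lemma
\ref{cluster} therefore produces
\begin{equation}\label{zsum}
\sum_{\rho\in\mathcal{Z}(t,a)}|\zeta'(\rho)|^b\ll
L^bW(t)^b\sum_{j=2}^Je^{-(y_j-\ep)ab}V_j(t)^b.
\end{equation}
Since $\theta\le\ep$, Lemma \ref{shift} also shows that
\begin{equation}\label{Xi}
\Xi(\rho)\ll e^{4\ep a}W(t)^{2k-1}H(t)\qquad(\rho\in\mathcal{Z}(t,a)).
\end{equation}

It remains to use the fact that $\mathcal{Z}(t,a)$ is usually empty
when $a$ is large. If it contains a zero $\rho$ then
$Q(\rho)M(\rho)\ll T^{-9}$ by (\ref{Q}), whence
$|Q(\rho)M(\rho)-1|\ge\tfrac12$. On the other hand $QM-1$ is supported
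on $T^{1-2\ep}\le n\le T^5$. Thus Lemma \ref{shift} yields
\begin{equation}\label{detect}
1\ll e^{-(1-3\ep)a}U(t)
\end{equation}
whenever $\mathcal{Z}(t,a)$ is non-empty. We may consequently multiply
the $j$-th term in (\ref{zsum}) by any fixed non-negative power of the
right-hand side of (\ref{detect}). We use the exponent
\[\lambda_j:=\frac43\left(1-\frac{b}{2j}-\frac{c}{q}\right),\]
which is non-negative for all $j\ge 2$ once $q$ is large enough.
Combining this with (\ref{toint}) and (\ref{Xi}) we find that
\[\Sigma\ll L^{1+b}\sum_{j=2}^J\sum_{a\ge 0}e^{\eta_ja}
\int_T^{3T}V_j(t)^bU(t)^{\lambda_j}H(t)^cW(t)^{2\kappa}dt,\]
where
\[\eta_j:=A+4c\ep-(y_j-\ep)b-(1-3\ep)\lambda_j.\]

We have $b/(2j)+3\lambda_j/4+c/q=1$, so that H\"older's inequality and
(\ref{three}) bound each integral by $O(TL^{\kappa^2})$. Moreover
$1/(j+1)\ge 2/(3j)$ for $j\ge 2$, and it follows that
\begin{equation}\label{eta}
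\eta_j\le A-\frac43+\frac{2b}{3J}+\frac{4c}{3q}+(4c+12)\ep
\qquad(2\le j\le J).
\end{equation}
We can now choose our parameters. Since $A<4/3$ we may take $J$ and
$q$ so large, and $\ep$ so small, that every $\lambda_j$ is
non-negative and the right-hand side of (\ref{eta}) is negative. These
choices depend only on $A,b$ and $c$. We then take any integer
$R\ge|\kappa|+J+q(k+1)$. The sums over $a$ converge, and Lemma
\ref{main} is proved.

We close this section by estimating
\[\Sigma_1:=\sum_{T<\gamma\le 2T}\zeta'(\rho)X(\rho)Y(1-\rho).\]
Here we use an unconditional formula of Benli, Elma and Ng
\cite[Theorem 1.1]{BEN}. It applies to polynomials of length at most
$T^\vartheta$, with $\vartheta<\tfrac12$, whose coefficients are
bounded by a fixed divisor function and satisfy $x(mn)\ll|x(m)x(n)|$
and $y(mn)\ll|y(m)y(n)|$. Our coefficients have these properties. For
if $x(mn)\ne 0$ then $m$ and $n$ are coprime, the factor $\phi$ equals
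1 at the smaller of them, and $\phi$ is non-increasing. The same
reasoning applies to $y$.

Write $\Phi(s,m)=\prod_{p\mid m}(1-p^{-s})$. For
$|\alpha|\le(15L)^{-1}$ the formula states that
\[\sum_{0<\gamma\le T}\zeta(\rho+\alpha)X(\rho)Y(1-\rho)
=\frac{T}{2\pi}\twosum{g,h,m}{(h,m)=1}\frac{y(gh)x(gm)}{ghm}K_\alpha(h,m)
+O(TL^{-1}),\]
where
\[K_\alpha(h,1)=h^{-\alpha}\left(\log\frac{T}{2\pi e}
+\frac{\zeta'}{\zeta}(1+\alpha)\right)
-\sum_{d\mid h}\Lambda(d)\Big(\frac hd\Big)^{-\alpha}
-\frac{\zeta(1-\alpha)}{1-\alpha}\Big(\frac{T}{2\pi}\Big)^{-\alpha}\]
and, for $m>1$,
\[K_\alpha(h,m)=-\frac{\Lambda(m)h^{-\alpha}}{\Phi(1+\alpha,m)}
-\frac{\Phi(\alpha,m)}{\Phi(1,m)}\,\frac{\zeta(1-\alpha)}{1-\alpha}
\Big(\frac{T}{2\pi m}\Big)^{-\alpha}.\]

We differentiate at $\alpha=0$, the error becoming $O(T)$ by Cauchy's
inequality. Only square-free $m\le N$ occur. The derivative $K'(h,m)$
vanishes if $\omega(m)\ge 3$, while
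\begin{align*}
K'(h,1)&=\tfrac12L^2+c_0+c_1\log h+(\Lambda*\log)(h)-\tfrac12\log^2h,\\
K'(h,p)&=\Phi(1,p)^{-1}(c(p)+\log h)\log p,\\
K'(h,pp')&=\Phi(1,pp')^{-1}(\log p)(\log p'),
\end{align*}
where $c_0$, $c_1$ and $c(p)$ are $O(L)$ and independent of $h$. Since
$y(n)$ is supported on square-free $n\le N^{1/2}$, for which
$\sum_{g\mid n}x(g)=k^{\omega(n)}$, the term $\tfrac12L^2$ contributes
$\tfrac12L^2\mathfrak{S}$ to the triple sum, with
\[\mathfrak{S}=\sum_n\frac{y(n)k^{\omega(n)}}{n}\ge
\sum_{n\le N^{1/4}}\frac{\mu^2(n)k^{2\omega(n)}}{n}\gg_k(\log N)^{k^2}.\]

The rest of $K'(h,m)$ is a sum of boundedly many expressions
$u(m)\sum_{d\mid h}\lambda(d)$. Here $\lambda$ is the indicator
function of $d=1$, or one of $\Lambda$, $\Lambda*\Lambda$ and
$\Lambda\log$. In every case $u$ and $\lambda$ are supported on
integers with at most two distinct prime factors, and
\[\sum_{m\le N}\frac{|u(m)|}{m}\sum_{d\le N}\frac{|\lambda(d)|}{d}
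\ll L\log N.\]
When $k<1$ we must retain the cancellation in the sum over $g$. We
therefore write
\[\phi\left(\frac{\log gm}{\log N}\right)=\int_{-\infty}^{\infty}
\widehat\phi(v)(gm)^{-w}dv,\qquad w=\frac{iv}{\log N},\]
keeping the restriction $m\le N$, and we collect the terms with
$gh=n$. The integer $n$ is square-free and coprime to $m$, and
\[\sum_{gh=n}(k-1)^{\omega(g)}g^{-w}\sum_{d\mid h}\lambda(d)
=\sum_{d\mid n}\lambda(d)\prod_{p\mid n/d}\left(1+(k-1)p^{-w}\right).\]
Thus each of our expressions contributes
\[\ll_k L\log N\int_{-\infty}^{\infty}|\widehat\phi(v)|\prod_{p\le N}
\left(1+\frac{k|1+(k-1)p^{-w}|}{p}\right)dv\ll_kL(\log N)^{k^2+1},\]
by (\ref{mert}). These implied constants do not depend on $\theta$. We
apply the same calculation at height $2T$, with $X$ and $Y$ unchanged,
and subtract. For large $T$ the outcome is
\[\Sigma_1=\frac{TL^2}{4\pi}\mathfrak{S}
+O_k\left(\theta TL^2(\log N)^{k^2}\right),\]
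which leads to our final lemma.

\begin{lemma}\label{first}
If $\theta$ is fixed and sufficiently small in terms of $k$, then
$|\Sigma_1|\gg TL^{k^2+2}$.
\end{lemma}

\section{Proof of the Theorems}

We first take $b=2k$ and $c=0$ in Lemma \ref{main}, so that
$\kappa=k$. When $T'\le T$ the zeros with $T'<\gamma\le 2T'$ then
contribute
\[\ll(T/T')^{A/2}\,T'L^{(k+1)^2}\]
to the sum in Theorem \ref{T2}, since $\beta-\tfrac12\le\tfrac12$.
Zeros of bounded height contribute $O(T^{A/2})$. As $A/2<1$ we may sum
over $T'=T/2,T/4,\ldots$, and Theorem \ref{T2} follows.

The map $\rho\mapsto\rho^*$ preserves ordinates and interchanges the
zeros on the two sides of the critical line. Hence (\ref{fe}) shows
that
\[J_k(T)\ll\twosum{0<\gamma\le T}{\beta\ge 1/2}
T^{2k(\beta-1/2)}|\zeta'(\rho)|^{2k}.\]
If $k<2/3$ we may take $A=2k$ in Theorem \ref{T2}, and we obtain the
upper bound in Theorem \ref{T1}.

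For the lower bound we apply H\"older's inequality to $\Sigma_1$, in
the manner of \cite{HS} and \cite{Gao}. Choose $\delta\in(0,1)$ so
small that
\[b:=\frac{1-2k\delta}{1-\delta}\]
lies in $(0,\tfrac43)$, and put $c=(1-\delta)^{-1}$. We fix $\theta$
small enough for Lemma \ref{first}, and for Lemma \ref{main} with
$A=b$. Then
\[|\Sigma_1|\le J_k(2T)^{\delta}\,\Sigma_2^{1-\delta},\qquad
\Sigma_2:=\sum_{T<\gamma\le 2T}|\zeta'(\rho)|^b|X(\rho)Y(1-\rho)|^c.\]
Since $Y$ has real coefficients we have
$|X(\rho)Y(1-\rho)|\le\Xi(\rho)=\Xi(\rho^*)$. Moreover
$b+c(2k-1)=2k$. It therefore follows from (\ref{fe}) and Lemma
\ref{main} that $\Sigma_2\ll TL^{1+b+k^2}$. Now
$(1+b)(1-\delta)=2-(2k+1)\delta$, so that Lemma \ref{first} gives
\[J_k(2T)^\delta\gg\frac{TL^{k^2+2}}{(TL^{1+b+k^2})^{1-\delta}}
=\left(TL^{(k+1)^2}\right)^{\delta}.\]
This completes the proof of Theorem \ref{T1}.

We turn finally to Theorem \ref{T3}, in which the lower bound is
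\cite[Theorem 1.2]{CH}. Let $F$, $G$ and $n$ be as in Lemma
\ref{cluster}. We shall show that
\begin{equation}\label{joint}
\int_{-1}^1|F(iy)|^{2k-2h}|F'(iy)|^{2h}dy\ll G^{2k},
\end{equation}
and for this we may assume that $G=1$. Let $d=d(y)$ be the distance
from $iy$ to the nearest zero of $F$, or 1 if this is smaller. Then
$|F(iy)|\le d$, because $|F'(z)|\le 1$ for $|z|\le 2$. The function
$-\log|F|$ is harmonic and non-negative in the open disc of radius $d$
about $iy$, so that Harnack's inequality gives
\[\left|\frac{F'}{F}(iy)\right|\le\frac{2}{d}\log\frac{1}{|F(iy)|}.\]
Choose $\delta\in(0,k)$ with $2h-2k+2\delta<1$. By (\ref{small}) the
integrand in (\ref{joint}) is
\[\ll|F(iy)|^{2k-\delta}d^{-2h}\le(5/6)^{n\delta}d^{2k-2h-2\delta}.\]
The integral of this last power of $d$ is $O(n+1)$, and (\ref{joint})
follows.

We apply (\ref{joint}) to $F(z)=\zeta(\tfrac12+it+z/L)$, for which $G$
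may be estimated by (\ref{sup}) with $a=0$ and $J=3$. We then
integrate over $T\le t\le 3T$ and use (\ref{three}) with $\kappa=k$.
Since $2k\le 4$ we conclude that
\begin{align*}
\int_T^{2T}|\zeta(\tfrac12+it)|^{2k-2h}|\zeta'(\tfrac12+it)|^{2h}dt
&\ll L^{2h}\int_T^{3T}(V_2(t)+V_3(t))^{2k}W(t)^{2k}dt\\
&\ll TL^{k^2+2h},
\end{align*}
which is the upper bound in Theorem \ref{T3}.

\begin{thebibliography}{99}

\bibitem{BEN} K. Benli, E. Elma and N. Ng, A discrete mean value of
the Riemann zeta function, arXiv:2311.13554.

\bibitem{BBLR} S. Bettin, H.M. Bui, X. Li and M. Radziwi\l\l, A
quadratic divisor problem and moments of the Riemann zeta-function,
\emph{J. Eur. Math. Soc.}, 22 (2020), 3953--3980.

\bibitem{Con} J.B. Conrey, At least two fifths of the zeros of the
Riemann zeta function are on the critical line, \emph{Bull. Amer.
Math. Soc.}, 20 (1989), 79--81.

\bibitem{CH} M.J. Curran and A. Heycock, Sharp bounds for joint
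moments of the Riemann zeta function, arXiv:2403.00902.

\bibitem{Gao} P. Gao, Sharp lower bounds for moments of
$\zeta'(\rho)$, arXiv:2106.03057.

\bibitem{Gar} M.Z. Garaev, One inequality involving simple zeros of
$\zeta(s)$, \emph{Hardy--Ramanujan J.}, 26 (2003), 18--22.

\bibitem{G1} S.M. Gonek, Mean values of the Riemann zeta-function and
its derivatives, \emph{Invent. Math.}, 75 (1984), 123--141.

\bibitem{G2} S.M. Gonek, On negative moments of the Riemann
zeta-function, \emph{Mathematika}, 36 (1989), 71--88.

\bibitem{Har} A.J. Harper, Sharp conditional bounds for moments of the
Riemann zeta function, arXiv:1305.4618.

\bibitem{HRS} W. Heap, M. Radziwi\l\l\ and K. Soundararajan, Sharp
upper bounds for fractional moments of the Riemann zeta function,
\emph{Q. J. Math.}, 70 (2019), 1387--1396.

\bibitem{HS} W. Heap and K. Soundararajan, Lower bounds for moments of
zeta and $L$-functions revisited, \emph{Mathematika}, 68 (2022),
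1--14.

\bibitem{Hej} D.A. Hejhal, On the distribution of
$\log|\zeta'(\tfrac12+it)|$, \emph{Number theory, trace formulas and
discrete groups}, 343--370, (Academic Press, Boston, 1989).

\bibitem{Hu} C.P. Hughes, \emph{On the characteristic polynomial of a
random unitary matrix and the Riemann zeta function}, Ph.D. thesis,
University of Bristol, 2001.

\bibitem{Ing} A.E. Ingham, On the estimation of $N(\sigma,T)$,
\emph{Quart. J. Math. Oxford}, 11 (1940), 291--292.

\bibitem{Jut} M. Jutila, Zeros of the zeta-function near the critical
line, \emph{Studies in pure mathematics}, 385--394, (Birkh\"auser,
Basel, 1983).

\bibitem{Kir} S. Kirila, An upper bound for discrete moments of the
derivative of the Riemann zeta-function, \emph{Mathematika}, 66
(2020), 475--497.

\bibitem{LS} A. Laurin\v{c}ikas and J. Steuding, A note on moments of
$\zeta'(1/2+i\gamma)$, \emph{Publ. Inst. Math. (Beograd) (N.S.)},
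76(90) (2004), 57--63.

\bibitem{MN} M.B. Milinovich and N. Ng, Lower bounds for moments of
$\zeta'(\rho)$, \emph{Int. Math. Res. Not.}, (2014), 3190--3216.

\bibitem{Ng} N. Ng, The fourth moment of $\zeta'(\rho)$, \emph{Duke
Math. J.}, 125 (2004), 243--266.

\bibitem{RS} M. Radziwi\l\l\ and K. Soundararajan, Moments and
distribution of central $L$-values of quadratic twists of elliptic
curves, \emph{Invent. Math.}, 202 (2015), 1029--1068.

\bibitem{Sel} A. Selberg, Contributions to the theory of the Riemann
zeta-function, \emph{Arch. Math. Naturvid.}, 48 (1946), 89--155.

\end{thebibliography}

\end{document}
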